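\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.19in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\L{{\mathbb L}}
\def\Gm{{\mathbb G}_m}
\def\O{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\rat{\dashrightarrow}
\def\git{/\!\!/}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Betti numbers and the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every step of the minimal model program lowers the canonical divisor, and with
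it the motivic measure of the space of arcs. We prove that the program can
nevertheless create cohomology. For every $M$ there is a sequence of flips and
divisorial contractions which starts and ends with a smooth complex projective
variety and multiplies the total Betti number by more than $M$. Consequently,
neither cohomology nor the derived category can be extended from smooth to
terminal varieties so as to decrease at every step of the program.
\end{abstract}

\maketitle

\section{Introduction}

Spaces of arcs are closely tied to the minimal model program. Locally,
de~Fernex and Docampo proved that each exceptional divisor on a minimal model
over a singular variety gives a maximal family of arcs through the singular
locus \cite{dFD16}. Globally, flips and divisorial contractions lower the
canonical divisor, so by the change of variables formula \cite{DL99} they lower
the measure of the space of arcs. For a smooth variety this measure is the class
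of the variety. Using the $p$-adic form of this argument, Wang showed that a
smooth variety with smaller canonical divisor has no more points over finite
fields of good reduction \cite[Corollary~3.3]{Wan98}. He also showed that smooth
minimal models have the smallest $H^2$ in their birational class, and suggested
that this is part of a minimal cohomology theory.

It is natural to expect that what the program removes is an actual piece of
cohomology. The strongest form of this expectation goes back to Bondal and Orlov
\cite{BO95} and to Kawamata \cite{Kaw02,Kaw17}: each step $X\rat X^+$ should
induce a fully faithful functor from the derived category of $X^+$ to that of
$X$. Kawamata proved this for toric steps, using the associated Deligne--Mumford
stacks \cite{Kaw05}. In general the program passes through terminal
singularities which are not quotients, and finding the right category for
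singular varieties is posed as an open problem in \cite{Kaw17}.

Recently N.~Zhang and S.~Zhang showed that an inequality of canonical divisors
between smooth varieties does not by itself give a fully faithful functor
\cite{ZZ26}. Our main result shows that the expectation fails for the minimal
model program itself, and already for the coarsest numerical invariant. We write
$b(Y)=\dim H^*(Y,\Q)$.

\begin{thm}
\label{t:main}
For every real number $M$ there is a birational map $Y\rat Y'$ between smooth
complex projective varieties which is a composition of flips and divisorial
contractions of $K$-negative extremal rays, and such that
\[
b(Y')>M\cdot b(Y).
\]
\end{thm}

There is no boundary and there are no flops. All intermediate varieties are
projective, $\Q$-factorial and terminal. Since both ends are smooth, the theorem
is insensitive to the way in which singular varieties are treated.

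\begin{cor}
\label{c:main}
Consider projective $\Q$-factorial terminal varieties of all dimensions, and the
flips and divisorial contractions $X\rat X^+$ between them.
\begin{enumerate}
\item
There is no real valued function $h$ such that $h(X)=b(X)$ for smooth $X$ and
$h(X^+)\le h(X)$ for every step.
\item
There is no assignment of $\C$-linear triangulated categories $\mathcal D(X)$
such that $\mathcal D(X)=D^b(\operatorname{coh}X)$ for smooth $X$ and every step
induces a fully faithful exact functor $\mathcal D(X^+)\to\mathcal D(X)$.
\end{enumerate}
\end{cor}

The theorem is a negative result, and its limits should be stated. It does not
decide the termination of flips, nor the Nash problem in higher dimensions. It
does exclude a proof of termination by a decreasing count, of arc families or of
anything else, which agrees with $b$ on smooth varieties. The dimension of our
examples is very large and grows with $M$, the variety $Y'$ is not a minimal
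model, and we say nothing about a single step between two smooth varieties. For
the behavior of Betti numbers in the program for threefolds, see \cite{Che16}.

\subsection{Outline of the proof}

We first construct two smooth toric fourfolds $X$ and $X'$, fibered over $\P^1$,
such that $K_X\ge K_{X'}$ on a common resolution. Each has one singular fiber.
Its Euler number exceeds that of the general fiber by $O(k)$ for $X$, and by a
number of order $k^2$ for $X'$, where $k$ is a parameter. After a base change
$\P^1\to\P^1$ of large degree, this excess dominates the total Betti number.

We then have to replace an inequality of canonical divisors by a run of the
minimal model program. One would like to go up from $X$ to the graph of
$X\rat X'$ and then down to $X'$. Going up lowers the canonical divisor only if
the new divisors are given negative coefficients $1-a$, and these are not
allowed. We obtain their effect from singularities: the Cox coordinate of each
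new divisor is replaced by the affine cone over a Fano hypersurface of index $a$.
The first and last models avoid the vertices of these cones. They are smooth
toric bundles over a product $V$ of hypersurfaces, and they are joined by two
passages to a relative canonical model.

The twisting spoils the fibration over $\P^1$ along a divisor $\Gamma\subset V$.
However, only the indices of the hypersurfaces are prescribed. If their degree
is very large, the cohomology of $\Gamma$ is negligible compared with that of
$V$, and the count made on the fourfolds survives.

\begin{rmk}
The wall crossings are standard variation of torus quotients \cite{DH98,Tha96},
whose use for factoring birational maps is due to Morelli and W\l odarczyk
\cite{Mor96,Wlo00}. Replacing a Cox coordinate by an affine space is the wedge
construction of toric topology \cite{BBCG15}. The idea of absorbing a positive
discrepancy in an auxiliary space with a group action also appears, in a
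different form, in the crepant resolutions of Satriano and Usatine \cite{SU23}.
\end{rmk}

\section{Notation and conventions}

We work over $\C$, and follow \cite{KM98} for the minimal model program and
\cite{CLS11} for toric varieties. For $s\in\R$ we put $s^+=\max(s,0)$ and
$s^-=\max(-s,0)$.

Let $X$ be a smooth complete toric variety with fan in $N_\R$. The log
discrepancy $A_X$ is the function on $N_\R$ which is linear on cones and equal
to $1$ on the primitive generators of the rays. An invariant divisor $D$ and an
invariant ideal $\fa$ define functions $\ord D$ and $\ord\fa$ on $N_\R$, which
are respectively linear and concave on each cone. They do not change under
pull-back. Blowing up a smooth invariant center of codimension two with ideal
$\fa$ replaces $A_X$ by $A_X-\ord\fa$. A function $\phi$ is \emph{strictly
convex} on a complete fan if it is linear on cones, and the cones are exactly
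the sets $\{\phi=\ell\}$ for linear functions $\ell\le\phi$. Our piecewise
linear functions take rational values on $N$.

Evaluating the Hodge--Deligne polynomial at $(-1,-1)$ extends $b$ from smooth
projective varieties to a ring homomorphism $b\colon K_0(\mathrm{Var})\to\Z$. It
sends $\L=[\A^1]$ to $1$. Hence, on a union of orbits in a toric variety, it
counts the fixed points.

\section{Quotients and canonical models}

This section collects two standard facts in the form in which we need them.

\subsection{Torus quotients}
\label{s:git}

Let $\xi_j$, for $j$ in a finite set $J$, be nonzero vectors in a lattice $N$
which generate $N$ as a group and $N_\R$ as a cone. Repetitions are allowed. Let
$T$ be the torus $\ker(\Gm^J\to N\otimes\Gm)$. For each $j$, let $C_j$ be an
affine space, or the affine cone over a smooth projective hypersurface of
positive dimension. Then $T$ acts on $C=\prod C_j$ by scaling the factors, and
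the invariant functions are constant. For $x\in C$ we put
\[
I(x)=\{j\in J\mid x_j=0\}.
\]
The stabilizer of $x$ is trivial if the $\xi_j$, $j\in I(x)$, are part of a
basis of $N$.

A vector $\theta\in\Q^J$ defines a rational character of $T$. Let $U_\theta$ be
its semistable locus. The quotient $U_\theta\git T$ is projective, and $\theta$
descends to an ample $\Q$-line bundle on it. Let $\Delta$ be a complete fan, and
let $J'\subset J$ be such that every ray of $\Delta$ contains some $\xi_j$ with
$j\in J'$. We say that $\theta$ has \emph{type} $(\Delta,J')$ if there is a
strictly convex function $\phi$ on $\Delta$ with $\theta_j\ge\phi(\xi_j)$ for
all $j$, and with equality exactly for $j\in J'$.

\begin{lem}
\label{l:git}
Suppose that $\theta$ has type $(\Delta,J')$. Then $x\in U_\theta$ if and only
if $I(x)\subset J'$ and the $\xi_j$, $j\in I(x)$, lie in one cone of $\Delta$.
The point $x$ is stable if $I(x)=\emptyset$. It is also stable if
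$I(x)=\{j\}\subset J'$ and $\xi_j$ spans a ray of $\Delta$ which contains no
other $\xi_i$ with $i\in J'$.
\end{lem}

\begin{proof}
By the usual criterion for torus actions (cf.\ \cite[Chapter~14]{CLS11}), $x$ is
semistable if and only if there is a linear function $\ell$ with
$\ell(\xi_j)\le\theta_j$ for all $j$ and with equality on $I(x)$. It is stable
if equality can be made to hold only on $I(x)$, and the $\xi_j$, $j\in I(x)$,
are linearly independent. Testing on the rays of $\Delta$, we see that the
inequalities are equivalent to $\ell\le\phi$. Both assertions now follow from
strict convexity.
\end{proof}

\subsection{Relative canonical models}

\begin{lem}
\label{l:mmp}
Let
\[
Y_0\longrightarrow Z\longleftarrow Y_1\longrightarrow Z'\longleftarrow Y_2
\]
be birational morphisms of projective varieties, with $Y_0$ and $Y_2$ smooth and
$Y_1$ normal. Assume that $Y_0\rat Y_1$ is an isomorphism in codimension one,
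that $K_{Y_1}$ is $\Q$-Cartier and ample over $Z$, and that $K_{Y_2}$ is ample
over $Z'$. Then $Y_0\rat Y_2$ is a composition of flips and divisorial
contractions.
\end{lem}

\begin{proof}
We may assume that $Z$ and $Z'$ are normal. By \cite{BCHM10}, a minimal model
program with scaling for $Y_0$ over $Z$ ends with a $\Q$-factorial terminal
variety $\widehat Y_1$, which maps to the canonical model of $Y_0$ over $Z$. The
relative canonical algebras of $Y_0$ and $Y_1$ agree, so this model is $Y_1$. In
particular $\widehat Y_1$ maps to $Z'$.

Next we run a program with scaling for $\widehat Y_1$ over $Z'$. Its output
$\widehat Y_2$ has a crepant birational morphism to the relative canonical
model. This model is $Y_2$, since $\widehat Y_1$ and $Y_2$ are terminal and
birational over $Z'$. As $Y_2$ is smooth, the morphism has no exceptional
divisors, and hence is an isomorphism. Finally, $Z$ and $Z'$ are projective, so
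the relative extremal rays that were contracted are extremal in the absolute
cones of curves.
\end{proof}

\section{Geometry of two toric degenerations}

Fix an integer $k\ge1$. Let $Q=\P^1\times\P^1$, with lattice $\Z^2$ and toric
boundary $D$. For $y\in\R^2$ we have $\ord D=|y|:=|y_1|+|y_2|$. Let $Q'$ be the
toric surface whose rays are spanned by the primitive vectors with $|y|\le k$,
and let $r$ be the number of these vectors. The triangle formed by the origin
and two consecutive vectors contains no other lattice point, so $Q'$ is smooth.
Since primitive vectors have positive density, $r/k\to\infty$ as $k\to\infty$.
By construction,
\begin{equation}
\label{eq:slack}
A_{Q'}(y)\ge|y|/k.
\end{equation}

\subsection{Absorbing a divisor}

\begin{lem}
\label{l:absorb}
Let $F$ be an invariant prime divisor on a smooth toric variety, and let
$B=B_1+\dots+B_s$ be a sum of invariant prime divisors different from $F$, with
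repetitions allowed. Blow up successively the copies of
$F\cap B_1,\dots,F\cap B_s$ on the proper transform of $F$. Then the log
discrepancy drops by $\min(\ord F,\ord B)$, and the final proper transform of
$F$ has order $(\ord F-\ord B)^+$.
\end{lem}

\begin{proof}
Each center is a smooth divisor, possibly empty, in the current proper transform
$F_i$, so $F_i\cong F$ throughout. The ideal of the next center is generated by
the equations of $F_i$ and of the pull-back of $B_{i+1}$. Thus the next blow-up
subtracts $\min(\ord F_i,\ord B_{i+1})$ from both the log discrepancy and
$\ord F_i$. The claim follows by induction.
\end{proof}

We call this operation \emph{absorbing $B$ into $F$}.

\subsection{The general fiber}

Let $H_0=\P^1\times Q$, with coordinates $(v,y)$ on its lattice, and let
$F=\{0\}\times Q$, so that $\ord F=v^+$. We put
\[
\lambda=v^-+A_{Q'}(y).
\]
This is the log discrepancy of the pair $(\P^1\times Q',\{0\}\times Q')$, whose
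boundary has Euler number $r$. The next proposition gives a pair with smaller
log discrepancy whose boundary has much less cohomology.

\begin{prop}
\label{p:H}
There are a smooth projective toric threefold $H$ over $H_0$, and a reduced
invariant divisor $G=\sum G_i$ on $H$, such that
\[
\ord G\le v^+,\qquad A_H-\ord G\le\lambda,\qquad \sum\chi(G_i)\le ck,
\]
where $c$ does not depend on $k$. Over the torus of $Q$, the pair $(H,G)$ agrees
with $(H_0,F)$.
\end{prop}

\begin{proof}
We proceed in three steps.

\emph{Step 1.} Let $H_1$ be obtained by absorbing $\P^1\times D$ into $F$. There
are four exceptional divisors $E_1,\dots,E_4$, whose sum has order
$\min(v^+,|y|)$. Let $F'$ and $D'$ be the proper transforms of $F$ and
$\P^1\times D$, and put $e_i=\ord E_i$ and $u=\ord D'$. Then
\[
u=(|y|-v^+)^+,\qquad \ord F'=(v^+-|y|)^+,\qquad e_i\le|y|.
\]
The reduced divisor $F'+\sum E_i$ has order $v^+$, and $A_{H_1}-v^+=v^-+u$. So
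far nothing depends on $k$.

\emph{Step 2.} Let $H_2$ be obtained by absorbing the pull-back of $2kD'$ into
$E_1,\dots,E_4$ in turn. Let $G$ be the proper transform of $F'+\sum E_i$. Each
center lies in exactly one of these five components. By Lemma~\ref{l:absorb},
the components of $G$ have orders
\begin{equation}
\label{eq:orders}
(v^+-|y|)^+\quad\text{and}\quad(e_i-2ku)^+,
\end{equation}
and
\begin{equation}
\label{eq:H2}
A_{H_2}-\ord G=v^-+u.
\end{equation}

While we absorb into $E_i$, this surface does not change. Any other component
$P$ is blown up at a point each time that the center meets the curve
$P\cap E_i$. By the projection formula this happens $2k(D'\cdot P\cdot E_i)$
times, where the intersection number is computed on $H_1$. This gives the bound
on $\sum\chi(G_i)$.

\emph{Step 3.} By \eqref{eq:slack} and \eqref{eq:H2}, the required inequality
holds wherever $u\le|y|/k$, and further blow-ups away from $G$ preserve it. It
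remains to obtain it on the set $\Omega=\{u>|y|/k\}$.

Let $R$ be the positive part of the invariant divisor on $H_2$ whose order is
$2ku-|y|$. Where $2ku>|y|$, all the functions in \eqref{eq:orders} vanish. Hence
no cone contains both a ray of $R$ and a ray of $G$, that is,
$R\cap G=\emptyset$. On $\Omega$ we have $\ord R>|y|$.

Write $Q'$ as the blow-up of an invariant ideal $\fc\subset\O_Q$, and choose
$s>0$ with $\ord\fc\le s|y|$. Let $H\to H_2$ be an equivariant principalization
of
\[
\fa=\fc\cdot\O_{H_2}+\O_{H_2}(-sR)
\]
by smooth centers lying over its cosupport \cite{Kol07}. This is an isomorphism
near $G$.

Let $w\in\Omega$, and let $\sigma$ be the cone of $H$ containing $w$ in its
relative interior. On $\sigma$, the function $\ord\fc-\ord\fa$ is concave and
nonnegative, and it vanishes at $w$. So it vanishes on $\sigma$. Thus $\ord\fc$
is linear on $\sigma$, which means that $\sigma$ maps into a cone of $Q'$.
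Therefore $\lambda$ is linear on $\sigma$. Now $\lambda\ge1$ at every lattice
point off the half-line $\{v\ge0,\ y=0\}$. This half-line is the ray of $F'$,
and it is not a ray of $\sigma$ because $\ord F'$ vanishes at $w$. Comparing
values on the generators of $\sigma$, we get $A_H(w)\le\lambda(w)$.

All centers lie over $D$, which proves the last assertion.
\end{proof}

\subsection{The total spaces}

Let $N=\Z^4$, with coordinates $(t,v,y)$. Let $X$ be obtained from
$\P^1\times H$ by absorbing $\P^1\times G$ into $\{0\}\times H$. Let
\[
X'=\operatorname{Bl}_{(0,0)}(\P^1\times\P^1)\times Q',
\]
where $(t,v)$ are the coordinates on the lattice of the first factor. Both are
smooth projective toric fourfolds, and we denote their fans by $\Sigma$ and
$\Sigma'$. For either fan, let $\delta$ be the number of maximal cones in
$\{t\ge0\}$ minus the number of maximal cones in $\{t\le0\}$.

\begin{prop}
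\label{p:X}
The following properties hold.
\begin{enumerate}
\item
The projection $t$ defines morphisms from $X$ and $X'$ to $\P^1$. On
$\{t\le0\}$, each fan is the product of the ray through $(-1,0,0)$ with a fan in
$\{t=0\}$.
\item
The plane $\{y=0\}$ is a union of cones, the same ones for $\Sigma$ and for
$\Sigma'$.
\item
$A_X\le A_{X'}$.
\item
$0<\delta(\Sigma)\le ck$ and $\delta(\Sigma')=r$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) is clear, and (2) holds because $X$ and $X'$ agree over the torus
of $Q$. By Lemma~\ref{l:absorb} and Proposition~\ref{p:H},
\[
A_X=|t|+(A_H-\ord G)+(\ord G-t^+)^+\le|t|+\lambda+(v^+-t^+)^+=A_{X'}.
\]
Blowing up a copy of $G_i$ adds $\chi(G_i)$ fixed points to the fiber over $0$.
So $\delta(\Sigma)=\sum\chi(G_i)$, and in the same way
$\delta(\Sigma')=\chi(Q')=r$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

By Proposition~\ref{p:X}, we can fix $k$ such that
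\begin{equation}
\label{eq:k}
\frac{r}{4\,\delta(\Sigma)}>M.
\end{equation}
The construction will depend on two more integers $d,m\ge2$, which are chosen at
the end.

\subsection{The weights}

Put $A'=A_{X'}+A_{Q'}(y)$. This function is linear on the cones of $\Sigma'$,
and
\begin{equation}
\label{eq:strict}
A_X<A'\quad\text{wherever }y\ne0.
\end{equation}
Let $\phi$ and $\phi'$ be strictly convex functions on $\Sigma$ and $\Sigma'$.
Let $\psi$ be the function which is linear on the cones of $\Sigma$ and agrees
with $\phi'$ on the rays of $\Sigma$. For a small rational $\epsilon>0$, put
\[
A_\epsilon=A_X+\epsilon(\psi-\phi').
\]
Let $\Sigma''$ be the fan of all intersections of a cone of $\Sigma$ with a cone
of $\Sigma'$. We call a ray of $\Sigma''$ \emph{new} if it is not a ray of
$\Sigma$. By Proposition~\ref{p:X}, on a new ray we have $t\ge0$ and $y\ne0$. By
\eqref{eq:strict}, we can fix $\epsilon$ so that $0<A_\epsilon<A'$ on all new
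rays, away from the origin.

We now define the data of \S\ref{s:git}, together with positive integers $a_j$.
The set $J$ is the disjoint union of three parts.
\begin{itemize}
\item
$J_0$ indexes the rays of $\Sigma$. Here $\xi_j$ is the primitive generator,
$a_j=1$, and $C_j=\A^1$.
\item
$J_1$ indexes the new rays. Here $\xi_j$ is a nonzero lattice vector on the ray
such that $a_j:=A_\epsilon(\xi_j)$ is an integer, and $C_j$ is the cone over a
smooth hypersurface $V_j\subset\P^{a_j+d-1}$ of degree $d$.
\item
$J_2$ indexes the $r$ rays of $\Sigma'$ which come from $Q'$. Here $\xi_j$ is
the primitive generator, $a_j=2$, and $C_j=\A^2$.
\end{itemize}
The $\xi_j$ and $a_j$ do not depend on $d$. In all three cases the canonical
sheaf of $C_j$ has a generator of weight $a_j$. Let $J_*$ consist of $J_2$ and
of those $j\in J_0$ with $y(\xi_j)=0$. The $\xi_j$ with $j\in J_*$ are the
primitive generators of the rays of $\Sigma'$, each taken once, and
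\begin{equation}
\label{eq:a}
a_j\le A'(\xi_j)\quad\text{for all }j\in J,\text{ with equality exactly for }j\in J_*.
\end{equation}

We define $\kappa,\alpha,\beta\in\Q^J$ by
\[
\kappa_j=t(\xi_j)^--a_j,\qquad
\alpha_j=\begin{cases}\phi(\xi_j)&j\in J_0\cup J_1,\\ \phi(\xi_j)+1&j\in J_2,\end{cases}
\qquad \beta_j=\phi'(\xi_j).
\]
Let $\theta^0$ be obtained from $\alpha$ by adding $1$ to the entries in $J_1$.
For a small rational $\eta>0$, put $\theta^1=\alpha+\eta\kappa$ and
$\theta^2=\beta+\eta\kappa$. We write $U_i=U_{\theta^i}$.

\begin{lem}
\label{l:types}
The vectors $\theta^0$, $\alpha$, $\theta^1$, $\beta$, $\theta^2$ have types
\[
(\Sigma,J_0),\quad(\Sigma,J_0\cup J_1),\quad(\Sigma'',J_0\cup J_1),\quad
(\Sigma',J),\quad(\Sigma',J_*),
\]
respectively. In particular,
$U_0\subset U_\alpha\supset U_1\subset U_\beta\supset U_2$.
\end{lem}

\begin{proof}
This is clear for $\theta^0$, $\alpha$ and $\beta$. On $J_0\cup J_1$, the vector
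$\theta^1$ is given by the function
\[
\phi+\eta(t^--A_\epsilon)
=\big(\phi+\eta(t^--A_X-\epsilon\psi)\big)+\eta\epsilon\phi'.
\]
For small $\eta$ the first summand is strictly convex on $\Sigma$. The second is
strictly convex on $\Sigma'$, so the sum is strictly convex on $\Sigma''$. On
$J_2$, the entries of $\theta^1$ exceed its values by $1+O(\eta)$. For
$\theta^2$ we use \eqref{eq:a} and the function $\phi'+\eta(t^--A')$, which is
strictly convex on $\Sigma'$. The inclusions follow from Lemma~\ref{l:git}.
\end{proof}

Note that $U_0$ and $U_2$ avoid the vertices of the cones $C_j$ for $j\in J_1$,
so they are smooth. The torus $T$ acts freely on both, since $\Sigma$ and
$\Sigma'$ are smooth fans.

\subsection{The varieties}

Let $\infty\in J_0$ be the index of $(-1,0,0)$. It is the only index with
$t(\xi_j)<0$. Let $V=\prod_{j\in J_1}V_j$, let $g$ be a general form on $V$ of
multidegree $(t(\xi_j))_{j\in J_1}$, and let $\Gamma\subset V$ be its zero
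locus, which is smooth. Put
\[
\mu=\prod_{j\in J_0\smallsetminus\{\infty\}}x_j^{t(\xi_j)},
\qquad f(z)=z_0^m-z_1^m.
\]
Since $t$ is linear and vanishes on $\xi_j$ for $j\in J_2$, the functions
$x_\infty$ and $g\mu$ have the same weight under $T$. For $i=0,1,2$, let
$W_i\subset(\A^2\smallsetminus0)\times U_i$ be the hypersurface
\begin{equation}
\label{eq:W}
f(z)\,x_\infty=z_1^m\,g\,\mu,
\end{equation}
and let
\[
Y_i=W_i\git(\Gm\times T)\ \subset\ \P^1\times(U_i\git T),
\]
where $\Gm$ scales $z$. No cone of our fans meets both $\{t<0\}$ and $\{t>0\}$.
Hence, for $x\in U_i$,
\begin{equation}
\label{eq:sep}
x_\infty=0\quad\Longrightarrow\quad x_j\ne0\text{ whenever }t(\xi_j)>0.
\end{equation}

\begin{lem}
\label{l:betti}
For $i=0,2$, the scheme $Y_i$ is a smooth projective variety, and
\[
b(Y_i)=b(V)\,(2\gamma_i+m\delta_i)+m\,b(\Gamma)\,\gamma_i,
\]
where $\delta_0=2^r\delta(\Sigma)$, $\delta_2=2^{r-2}r$, and $\gamma_0,\gamma_2$
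do not depend on $d$ or $m$.
\end{lem}

\begin{proof}
Consider a point of $W_i$. If $f(z)\ne0$, then the derivative of \eqref{eq:W}
with respect to $x_\infty$ is nonzero. If $f(z)=0$, then $z_1\ne0$ and $g\mu=0$.
In that case, if $x_\infty\ne0$ then the differential in $z$ is
$x_\infty\,df\ne0$. If $x_\infty=0$, then $\mu\ne0$ by \eqref{eq:sep}, so $g=0$,
and the differential is a nonzero multiple of $dg$. Thus $W_i$ is smooth, and so
is its free quotient $Y_i$.

The torus $T$ surjects onto $\Gm^{J_1}$ with connected kernel, because the
$\xi_j$ with $j\in J_0$ generate $N$. Therefore $U_i/T\to V$ is a Zariski
locally trivial bundle. Its fiber $F_i$ is a smooth projective toric variety
with homogeneous coordinates $x_j$, $j\in J_0\cup J_2$. Let $S_i=\{\mu=0\}$ and
$\Phi_i=\{x_\infty=0\}$ be the two invariant fibers of
$(\mu:x_\infty)\colon F_i\to\P^1$. By Proposition~\ref{p:X}(1), the function
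$x_\infty/\mu$ identifies $F_i\smallsetminus S_i$ with $\A^1\times\Phi_i$.

It follows that $Y_i\to\P^1\times V$ is piecewise trivial. Its fiber is $\Phi_i$
where $f\ne0$, it is $S_i$ where $f=0$ and $g\ne0$, and it is $F_i$ where
$f=g=0$. These fibers are connected, so $Y_i$ is irreducible. Moreover
\[
[Y_i]=(\L+1-m)[V][\Phi_i]+m\big([V]-[\Gamma]\big)[S_i]
+m[\Gamma]\big([S_i]+\L[\Phi_i]\big).
\]
Applying $b$ gives the formula, with $\gamma_i=b(\Phi_i)$ and
$\delta_i=b(S_i)-b(\Phi_i)$.

It remains to count fixed points. A fixed point of $F_0$ is given by a maximal
cone of $\Sigma$ and a coordinate axis in each of the $r$ planes $C_j$,
$j\in J_2$. A maximal cone of $\Sigma'$ contains exactly two $\xi_j$ with
$j\in J_2$, and a fixed point of $F_2$ is given by such a cone and an axis in
each of the other $r-2$ planes. In both cases the point lies in $S_i$ or in
$\Phi_i$ according as the cone lies in $\{t\ge0\}$ or in $\{t\le0\}$. Thus
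$\delta_0=2^r\delta(\Sigma)$ and $\delta_2=2^{r-2}\delta(\Sigma')=2^{r-2}r$.
\end{proof}

\begin{lem}
\label{l:program}
The natural map $Y_0\rat Y_2$ is a composition of flips and divisorial
contractions.
\end{lem}

\begin{proof}
We check the hypotheses of Lemma~\ref{l:mmp}. Let $W^\circ$ be the part of the
hypersurface \eqref{eq:W} where $z\ne0$ and $I(x)$ is either empty or a single
element of $J_0$. By Lemmas~\ref{l:git} and~\ref{l:types}, its points are stable
for both $\theta^0$ and $\theta^1$. So its quotient $Y^\circ$ is open in $Y_0$
and in $Y_1$, with inverse image $W^\circ$ in both cases. By
Lemma~\ref{l:betti}, $W^\circ$ is smooth and irreducible.

We claim that $W_i\smallsetminus W^\circ$ has codimension at least two in $W_i$,
for $i=0,1$. Let $I$ be the set $I(x)$ for a point of this complement. The
subvariety $C_I=\{x_j=0\text{ for all }j\in I\}$ is irreducible, of codimension
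at least two in $C$. If $\infty\notin I$, then $x_\infty$ does not vanish
identically on $C_I$. If $\infty\in I$, then $g\mu$ does not, by \eqref{eq:sep}.
As $f$ and $z_1^m$ are linearly independent, \eqref{eq:W} is a nontrivial
equation on $\A^2\times C_I$. The claim follows.

The scheme $W_1$ is a local complete intersection, so by the claim it is normal
and irreducible. Hence so is $Y_1$. A prime divisor in
$Y_i\smallsetminus Y^\circ$ would be Cartier at its generic point, and its
inverse image would contain a divisor of $W_i$. The claim rules this out, so
$Y_0\rat Y_1$ is an isomorphism in codimension one.

The points with $I(x)=\emptyset$ are stable for all five characters, and give a
common dense open subset of $Y_0$, $Y_1$ and $Y_2$. Let $Z$ and $Z'$ be its
closures in $\P^1\times(U_\alpha\git T)$ and in $\P^1\times(U_\beta\git T)$. The
inclusions in Lemma~\ref{l:types} induce birational morphisms
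\[
Y_0\longrightarrow Z\longleftarrow Y_1\longrightarrow Z'\longleftarrow Y_2.
\]

Write $L_\theta$ for the $\Q$-line bundle defined by a character $\theta$.
Equation \eqref{eq:W} has degree $m$ in $z$ and has the same $T$-weight as
$x_\infty$. By adjunction, the canonical class of the free quotients $Y^\circ$
and $Y_2$ is $\O_{\P^1}(m-2)+L_\kappa$. Therefore
\[
K_{Y_1}\sim_\Q\O_{\P^1}(m-2)+\tfrac1\eta(L_{\theta^1}-L_\alpha),
\qquad
K_{Y_2}\sim_\Q\O_{\P^1}(m-2)+\tfrac1\eta(L_{\theta^2}-L_\beta).
\]
The classes $\O_{\P^1}(1)$ and $L_\alpha$ are pulled back from $Z$, and
$L_{\theta^1}$ is ample over $Z$. So $K_{Y_1}$ is $\Q$-Cartier and ample over
$Z$. In the same way, $K_{Y_2}$ is ample over $Z'$.
\end{proof}

We can now conclude. By Lemma~\ref{l:betti},
\[
\frac{b(Y_2)}{b(Y_0)}
=\frac{\delta_2+\gamma_2\big(2/m+b(\Gamma)/b(V)\big)}
{\delta_0+\gamma_0\big(2/m+b(\Gamma)/b(V)\big)}.
\]
By Lemma~\ref{l:small} in the Appendix, $b(\Gamma)/b(V)\to0$ as $d\to\infty$. So
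for large $d$ and $m$ the ratio is arbitrarily close to
$\delta_2/\delta_0=r/(4\delta(\Sigma))$, which exceeds $M$ by \eqref{eq:k}. In
view of Lemma~\ref{l:program}, the varieties $Y=Y_0$ and $Y'=Y_2$ satisfy
Theorem~\ref{t:main}. \qed

\section{Derived categories}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Take $Y\rat Y'$ as in Theorem~\ref{t:main}, with $M=1$. A function $h$ as in (1)
would give $b(Y')\le b(Y)$, a contradiction.

An assignment as in (2) would give, by composition, a fully faithful exact
functor $\Psi\colon D^b(\operatorname{coh}Y')\to D^b(\operatorname{coh}Y)$. By
Orlov's theorem, $\Psi$ and its right adjoint are Fourier--Mukai functors. Their
composition is isomorphic to the identity, so the convolution of their kernels
is the structure sheaf of the diagonal of $Y'$. The induced maps on rational
cohomology then compose to the identity of $H^*(Y',\Q)$; see
\cite[Chapter~5]{Huy06}. Again $b(Y')\le b(Y)$, a contradiction.
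\end{proof}

\appendix

\section{Divisors in products of hypersurfaces}

\begin{lem}
\label{l:small}
Fix integers $a_1,\dots,a_s\ge1$ and $h_1,\dots,h_s\ge0$. Let $V=\prod V_j$,
where $V_j\subset\P^{a_j+d-1}$ is a smooth hypersurface of degree $d$, and let
$\Gamma\subset V$ be a smooth divisor of multidegree $(h_j)$. Then
$b(\Gamma)/b(V)\to0$ as $d\to\infty$.
\end{lem}

\begin{proof}
The factors with $h_j=0$ split off from both $V$ and $\Gamma$, and if all $h_j$
vanish then $\Gamma$ is empty. So we may assume that $\Gamma$ is ample. Put
$n_j=a_j+d$. The primitive middle cohomology of $V_j$ has rank
\[
p_j=\frac{(d-1)^{n_j}+(-1)^{n_j}(d-1)}{d}\ \sim\ e^{-1}d^{\,n_j-1},
\]
and $b(V_j)=p_j+n_j-1$. Hence $b(V)\sim\prod p_j$, and the sum $\beta$ of the
Betti numbers of $V$ below the middle degree is $o(b(V))$. By the Lefschetz
hyperplane theorem and Poincar\'e duality,
\[
b(\Gamma)\le|\chi(\Gamma)|+4\beta.
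\]

Let $\zeta_j$ be the hyperplane class of $V_j$. The coefficient of $\zeta_j^i$
in $c(T_{V_j})=(1+\zeta_j)^{n_j}/(1+d\zeta_j)$ has absolute value at most
$d^i(1+1/d)^{n_j}$, which is at most $e^2d^i$ for $d\ge a_j$. Therefore
\[
\Big|\int_{V_j}c(T_{V_j})\,\zeta_j^{\,l}\Big|\le e^2d^{\,n_j-1-l}
\quad\text{for all }l\ge0.
\]
With $\zeta=\sum h_j\zeta_j$ and $h=\sum h_j$, the multinomial expansion gives,
for large $d$,
\[
|\chi(\Gamma)|=\Big|\int_Vc(T_V)\,\frac{\zeta}{1+\zeta}\Big|
\le e^{2s}\Big(\prod_jd^{\,n_j-1}\Big)\sum_{l\ge1}\Big(\frac hd\Big)^l
=O\big(b(V)/d\big).\qedhere
\]
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BBCG15]{BBCG15}
A.~Bahri, M.~Bendersky, F.~R. Cohen and S.~Gitler,
\emph{Operations on polyhedral products and a new topological construction of
infinite families of toric manifolds},
Homology Homotopy Appl. \textbf{17} (2015).

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan,
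\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BO95]{BO95}
A.~Bondal and D.~Orlov,
\emph{Semiorthogonal decomposition for algebraic varieties},
arXiv:alg-geom/9506012.

\bibitem[Che16]{Che16}
H.-K. Chen,
\emph{Betti numbers in three dimensional minimal model program},
arXiv:1605.04372.

\bibitem[CLS11]{CLS11}
D.~Cox, J.~Little and H.~Schenck,
\emph{Toric varieties}, Grad. Stud. Math. \textbf{124}, Amer. Math. Soc., 2011.

\bibitem[dFD16]{dFD16}
T.~de~Fernex and R.~Docampo,
\emph{Terminal valuations and the Nash problem},
Invent. Math. \textbf{203} (2016), 303--331.

\bibitem[DL99]{DL99}
J.~Denef and F.~Loeser,
\emph{Germs of arcs on singular algebraic varieties and motivic integration},
Invent. Math. \textbf{135} (1999), 201--232.

\bibitem[DH98]{DH98}
I.~Dolgachev and Y.~Hu,
\emph{Variation of geometric invariant theory quotients},
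Publ. Math. IH\'ES \textbf{87} (1998), 5--56.

\bibitem[Huy06]{Huy06}
D.~Huybrechts,
\emph{Fourier--Mukai transforms in algebraic geometry},
Oxford Univ. Press, 2006.

\bibitem[Kaw02]{Kaw02}
Y.~Kawamata,
\emph{$D$-equivalence and $K$-equivalence},
J. Differential Geom. \textbf{61} (2002), 147--171.

\bibitem[Kaw05]{Kaw05}
Y.~Kawamata,
\emph{Log crepant birational maps and derived categories},
J. Math. Sci. Univ. Tokyo \textbf{12} (2005), 211--231.

\bibitem[Kaw17]{Kaw17}
Y.~Kawamata,
\emph{Birational geometry and derived categories}, arXiv:1710.07370.

\bibitem[Kol07]{Kol07}
J.~Koll\'ar,
\emph{Lectures on resolution of singularities}, Princeton Univ. Press, 2007.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori,
\emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Mor96]{Mor96}
R.~Morelli,
\emph{The birational geometry of toric varieties},
J. Algebraic Geom. \textbf{5} (1996), 751--782.

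\bibitem[SU23]{SU23}
M.~Satriano and J.~Usatine,
\emph{Crepant resolution of log-terminal singularities via Artin stacks},
preprint, 2023.

\bibitem[Tha96]{Tha96}
M.~Thaddeus,
\emph{Geometric invariant theory and flips},
J. Amer. Math. Soc. \textbf{9} (1996), 691--723.

\bibitem[Wan98]{Wan98}
C.-L. Wang,
\emph{On the topology of birational minimal models},
J. Differential Geom. \textbf{50} (1998), 129--146; arXiv:math/9804050.

\bibitem[W\l o00]{Wlo00}
J.~W\l odarczyk,
\emph{Birational cobordisms and factorization of birational maps},
J. Algebraic Geom. \textbf{9} (2000), 425--449.

\bibitem[ZZ26]{ZZ26}
N.~Zhang and S.~Zhang,
\emph{Counterexamples to the inequality part of the DK conjecture in every
dimension at least three}, arXiv:2612.01502.

\end{thebibliography}

\end{document}
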